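# Finite-time singularities for two-phase gravity Stokes flow with arbitrarily small viscosity contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gancedo, Granero-Belinchón and Salguero proved that the interface between two fluids of equal viscosity in planar gravity Stokes flow stays regular for all time. We show that an arbitrarily small viscosity contrast destroys this property. For every $k$ and every sufficiently small nonzero contrast, some $C^k$ interface becomes singular in finite time, whichever fluid is heavier. The mechanism is a cascade in which each scale amplifies the strain at second order in the contrast.

## 1. Introduction

Two fluids with constant viscosities $\mu^\pm>0$ and densities $\varrho^\pm$ fill $\mathbb T\times\mathbb R$. They occupy the regions $\Omega^\pm(t)$ above and below a curve $\Gamma(t)$, parametrized by $z(\alpha+2\pi,t)=z(\alpha,t)+(2\pi,0)$. Without inertia or surface tension,
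$$-\operatorname{div}(2\mu Du)+\nabla p=-\varrho e_2,\qquad \operatorname{div}u=0,\qquad \partial_tz=u(z,t).\tag{1}$$
Here $Du$ is the symmetric gradient, $\nabla u\in L^2$, and velocity and traction are continuous across $\Gamma$. The arc-chord constant is $\|z\|_*=\sup|\alpha-\beta|/|z(\alpha)-z(\beta)|$.

**Previous results.**

- For $\mu^+=\mu^-$, every arc-chord $C^{1,\gamma}$ interface is globally regular, by Gancedo, Granero-Belinchón and Salguero [9]. See [1, 10, 14] for other geometries. Length or curvature can grow, but only in infinite time [8].
- For unequal viscosities, the corresponding Navier–Stokes question is the variable-viscosity case of Lions' patch problem [16]. Paicu–Zhang [18] and Gancedo–García-Juárez [7] prove global regularity for small contrast; in [7] the threshold is chosen after the data. Liao–Zimmermann [15] allow any contrast for small data.
- Singularities are known for a *single* viscous fluid with a free surface: cusps under suction [11] and splashes [2].

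To my knowledge, no finite-time singularity was known for the interface between two viscous fluids in (1).

**Theorem 1.** *For every integer $k\ge2$ there is $\delta_k>0$ with the following property. Let $\varrho^+\ne\varrho^-$ and $0<|\mu^+/\mu^--1|<\delta_k$. For every $T>0$ there is an initial curve $z_0\in C^k$ with $\|z_0\|_*<\infty$ whose solution has lifespan $T_*\le T$. For every $\gamma\in(0,1)$,*
$$\limsup_{t\uparrow T_*}\big(\|\partial_\alpha z(t)\|_{C^\gamma}+\|z(t)\|_*\big)=\infty .$$

No solid boundary is used, and gravity is the only force. Thus equal viscosity is an isolated case of global regularity, in every class of finite smoothness. The proof is by contradiction, so it does not describe the first singularity. It does not cover $C^\infty$ data at a fixed contrast, large contrasts, or inertia.

**Idea.** Near a stagnation point, $u\approx s\,(-x,y)$. This flow preserves the form of a comb, whose horizontal pieces lie on the stable axis and whose teeth are vertical. To first order in the contrast $\delta$, a tooth does not change the strain rate $s$ at smaller scales. To second order, it multiplies $s$ by $1+c\delta^2$ with $c>0$. New teeth grow from tiny perturbations of the central horizontal piece, and each generation runs faster than the last.

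The horizontal pieces are unstable, so we select the initial curve by a degree argument. We never need regularity of the teeth, only their position. The hyperbolic geometry is inspired by [12], and the scale-by-scale amplification by [4].

## 2. Tools

We may assume $k\ge4$. Rescale so that $\mu^-=1$, $\mu^+=1+2\delta$ and $g=\varrho^+-\varrho^-=\pm1$. Then
$$-\Delta u+\nabla p=\operatorname{div}(4\delta 1_{\Omega^+}Du)-g1_{\Omega^+}e_2.\tag{2}$$
Put
$$\varepsilon=|\delta|,\quad \ell=\log(1/\varepsilon),\quad \kappa=\varepsilon^2/2,\quad N=\varepsilon^{-10},\quad A=\operatorname{diag}(-1,1).$$
Constants depend only on $k$ unless indicated, and $\varepsilon$ is small. We write $O^*(a)$ for $O(\ell^Ca)$, and $o(1)$ refers to $\varepsilon\to0$. The $L^3$ mean over a ball $B$ is $\langle\cdot\rangle_B$. We identify $\mathbb R^2$ with $\mathbb C$ and write $u=(u^x,u^y)=(-\psi_y,\psi_x)$.

### 2.1 Local theory

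We recall the standard contour formulation. On $\Gamma$, the expression $(1+\delta)u-2\delta\mathcal Du$ equals the equal-viscosity velocity of [9], where $\mathcal D$ is the periodic Stokes double layer. The operator $1+\delta-2\delta\mathcal D$ is invertible on $C^{m,\gamma}$, because $\mathcal D$ is compact and the energy identity gives injectivity. Layer potentials depend analytically on the curve in Schauder spaces [13].

Hence (1) is an ODE with a smooth vector field on the open set of arc-chord curves in $C^{m,\gamma}$, for $m\ge1$ and $0<\gamma<1$. Solutions are unique, depend continuously on the data, and preserve the symmetry $x\mapsto-x$.

The flow commutes with shifts of $\alpha$. Differentiating in the shift, as in [6], shows that a $C^{k,1}$ datum has the same lifespan in all $C^{m,\gamma}$ with $m\le k$. If the quantity in Theorem 1 stays bounded, the trajectory is precompact among arc-chord curves in $C^{1,\gamma/2}$ and can be continued. So it suffices to find a $C^{k,1}$ datum with lifespan at most $T$. We may assume $T\le\varepsilon^{10}$.

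### 2.2 The curvature equation gains a derivative

Let $a$ be arclength, $\mathbf t$ the tangent, $\mathbf n=i\mathbf t$, and $K$ the curvature. Direct differentiation gives
$$\partial_t(z_\alpha\times z_{\alpha\alpha})=|z_\alpha|^3R[u],\qquad R[u]=\mathbf n\cdot u_{aa}+K\,\mathbf t\cdot u_a.\tag{3}$$
If a divergence-free field $V$ is $C^1$ and piecewise $C^2$, then $R[V]=\mathbf n\cdot\nabla^2V(\mathbf t,\mathbf t)$.

**Lemma 2.** *Suppose $\Gamma\cap B_1$ is a $C^3$ graph $y=h(x)$ through $0$ with $|h_x|\le1/10$. Let $u$ solve (2) in $B_1$, with any $g\in\mathbb R$. For a constant trace-free matrix $A_0$, set $M=\langle\nabla u-A_0\rangle_{B_1}+\varepsilon|A_0|+|g|$. In $B_{1/2}$:*

*(a) If $|h_{xx}|\le1$, then $|\nabla u-A_0|+|R[u]|\lesssim M$.*

*(b) If $1\le i<k$ and $\|h_{xx}\|_{C^{i-1,1/2}}\le1$, then $\|u_a\|_{C^i(\Gamma)}+\|R[u]\|_{C^i(\Gamma)}\lesssim\langle\nabla u\rangle_{B_1}+|g|$.*

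*Proof.* We use the interior Schauder estimates of [3, 5] for piecewise constant viscosity. Suppose the interface is $C^{1,1}$ (respectively $C^{i+1,1/2}$), and the force is the divergence of a piecewise $C^{1/2}$ (respectively $C^{i,1/2}$) tensor. Then the velocity gradient has the same piecewise regularity as that tensor. Applied to $u-A_0z$, this gives all the claims except those on $R$.

Normalize $u(0)=0$. With $\theta=\arg(\zeta-z)$, let
$$\mathcal Du(z)=\frac1{2\pi}\int_{\zeta\in\Gamma\cap B_{7/8}}(u+\bar ue^{2i\theta})\,d\theta .$$
This double layer jumps by $u$ and has continuous traction. So $V=\mu u-2\delta\mathcal Du$ solves the one-fluid Stokes system in $B_{3/4}$ with force $-g1_{\Omega^+}e_2$. Also $V-A_0z=O(M)$, and $(1+\delta)u=V+2\delta\mathcal Du$ on $\Gamma$. The Schauder estimates applied to $\nabla V$ bound $R[V]$ as required.

Integrating by parts, $2\pi\mathcal Du$ is a sum of smooth divergence-free endpoint terms and
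$$-\int Z(\theta,u_a(\zeta))\,|d\zeta|,\qquad Z(\theta,b)=b\theta+\bar be^{2i\theta}/(2i).$$
For fixed $\zeta$ and $b$, the field $z\mapsto Z$ is divergence free. With $e=(\zeta-z)/|\zeta-z|$,
$$\partial_\theta Z=2(b\cdot e)e,\qquad\theta_a=\frac{\mathbf n\cdot e}{|\zeta-z|},\qquad\nabla^2\theta(\mathbf t,\mathbf t)=\frac{2(\mathbf n\cdot e)(\mathbf t\cdot e)}{|\zeta-z|^2}.$$
Therefore
$$R[Z]=\theta_a^2\,\{4(b\cdot e)(\mathbf t\cdot e)+\mathbf n\cdot\partial_\theta^2Z\}.$$
On $\Gamma\times\Gamma$, modulo $\pi$, the angle $\theta$ is the argument of a divided difference of the curve. In case (a), $\theta_a$ is bounded. In case (b), its first $i-1$ derivatives are bounded too, and Taylor's formula gives $\partial_a^{i+1}\theta=O(|\zeta-z|^{-1/2})$, which is integrable. ∎

### 2.3 Estimates that do not use the shape of the interface

For $\delta=0$ and the interface $y=a_0g\cos x$, linearization gives
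$$u^y=\tfrac{a_0}4(1+|y|)e^{-|y|}\cos x+O(a_0^2)$$
smoothly near $P=(0,-1)$. Fix $a_0>0$ so small that $\partial_yu^y(P)>0$. Call this interface $\Gamma_b$ and its upper region $\Omega_b$.

Fix a radial $\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$ and $\int|z|^2\varphi=0$. Let $\varphi_r=r^{-2}\varphi(\cdot/r)$. The strain at scale $r$ is
$$s(r)=\int\varphi_r\,\partial_yu^y .$$
For symmetric flows, $\int\varphi_r\nabla u=s(r)A$.

**Lemma 3.** *Let $\Omega^+$ be symmetric and differ from $\Omega_b$ by a set of area $O(\varepsilon)$ in $\{|y|\le2\}$. Move the origin to a point of the symmetry axis within $O(\varepsilon)$ of $P$. Then $|u|\lesssim1$, and $s(r)\asymp1$ for $\varepsilon^{50}\le r\le\varepsilon^4$. For $r'\le r\le\varepsilon^4$ and $|z|,|z'|\le r$,*
$$s(r)\ge r^{1/10},\qquad|r\partial_rs|\lesssim\varepsilon s,\tag{4}$$
$$\langle\nabla u-s(r)A\rangle_{B(z,r')}\lesssim\varepsilon s(r)(r/r')^{C\varepsilon}\log(2r/r'),\tag{5}$$
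$$u(z)-u(z')=s(r)\big[A(z-z')+O^*(\varepsilon|z-z'|+\varepsilon^4r)\big].\tag{6}$$

*Proof.* Suppose $-\Delta V+\nabla p=\operatorname{div}M+b$ and $\operatorname{div}V=0$. Let $\operatorname{osc}_r$ be the $L^3$ mean oscillation of $\nabla V$ on concentric balls of radius $r$. Comparison with homogeneous Stokes flows gives the usual Campanato estimate
$$\operatorname{osc}_r\lesssim(r/r_0)^{1/2}\operatorname{osc}_{r_0}+\sup_{r\le r'\le r_0}(r/r')^{1/2}\big(\langle M\rangle_{B_{r'}}+r'\|b\|_\infty\big).\tag{7}$$
Energy and perturbative $L^3$ estimates for (2) bound $u$ in $W^{1,3}$ on unit balls. They also show that $\nabla u$ tends in $L^2$ to the gradient of the base flow as $\varepsilon\to0$. Thus $s(r_1)\gtrsim1$ at any small fixed radius $r_1$.

By (7),
$$\operatorname{osc}_r\lesssim r^{1/2}+\varepsilon\sup_{r\le r'\le1}(r/r')^{1/2}\langle\nabla u\rangle_{B_{r'}}.$$
Also $|r\partial_rs|\lesssim\operatorname{osc}_r$. Induction over dyadic scales gives the bounds on $s$, and $\operatorname{osc}_r\lesssim\varepsilon s(r)$ for $r\le2\varepsilon^4$. The same induction centered at $z$, starting from radius $r$, gives (5). Morrey's inequality on a ball of radius comparable to $|z-z'|+\varepsilon^3r$ gives (6). ∎

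Our data will satisfy the hypotheses of Lemma 3, and these persist for $t\le T$. The origin follows the central particle of the interface, so $u(0)=0$.

The *clock at scale $r$* is $d\sigma=s(r,t)\,dt$, and a dot denotes $d/d\sigma$. By (4), clocks at scales with ratio at most $e^{C\ell^2}$ agree up to a factor $1+O^*(\varepsilon)$.

## 3. The shooting problem

### 3.1 The first-order model

In the upper half-plane $\Pi$, let
$$f(z)=1+\frac i\pi\log\frac{1+z}{1-z},\qquad F(z)=\int_0^zf,\qquad\psi_1=2y\operatorname{Re}F-2\operatorname{Im}\int_0^zF.$$
On the real axis, $\operatorname{Re}f=1_{(-1,1)}$ and $\operatorname{Im}f=\frac1\pi\log\big|\frac{1+x}{1-x}\big|$. Extend $\psi_1$ evenly in $y$, and let $v$ be its velocity field. In $\Pi$,
$$v=(2y\operatorname{Im}f,\ 2y\operatorname{Re}f-2\operatorname{Im}F),\qquad\psi_{1,xx}-\psi_{1,yy}=4y\operatorname{Re}f',\qquad\psi_{1,xy}=-2y\operatorname{Im}f'.\tag{8}$$
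Let $S=\{|x|<1,\ y>0\}$. Then $\Delta^2\psi_1=-8\partial_x\partial_y1_S$, that is,
$$-\Delta v+\nabla p=\operatorname{div}(4\cdot1_SA).$$
The field $v$ is log-Lipschitz. Define $W=0$ for $y\le0$, and for $y>0$ set
$$W'(y)=\operatorname{Im}f(1+iy)=\tfrac1{2\pi}\log(1+4/y^2).$$

### 3.2 Initial curves

Everything is symmetric in $x$, and we often describe only $x\ge0$. Given *edges* $x_1>\dots>x_J>0$ with $J$ odd, the *flat set* is
$$I=\{|x|\le x_J\}\cup\bigcup_n\{x_{2n}\le|x|\le x_{2n-1}\}.$$
The interval $[x_{2n+1},x_{2n}]$ is *tooth $n$*, and $[x_1,2x_1]$ is tooth $0$. Set $\varsigma_j=(-1)^{j+1}$.

Fix a large integer $n_0$ and take $x_j(0)=N^{-j-1}$ for $1\le j\le2n_0+1$. In coordinates centered at $P$, build a smooth embedded curve $\Gamma^0$ as follows.

1. Take the segments $I\times\{0\}$.
2. Continue them at each edge into the wall $x/x_j=1+\varsigma_j(\varepsilon^4+\delta W(y/x_j))$, $y\ge0$. Round each corner within distance $\varepsilon^5x_j$.
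3. Join the two walls of each tooth $n\ge1$ inside $\{|x|\le\varepsilon^2y/2\}$.
4. Continue the outermost walls up to $\Gamma_b$, join them to it smoothly, and delete the arc of $\Gamma_b$ between them.

Parametrize $\Gamma^0$ so that $\alpha=x$ on $I\times\{0\}$. The upper fluid lies just above these segments.

The unknowns form a Banach space $\mathcal X$. They are an even function $h_0\in C^{k,1/2}([-2x_1(0),2x_1(0)])$ with $h_0(0)=0$, and a bounded sequence $(c_n)_{n\ge1}$ in $\mathbb R^2$. The initial curve is the image of $\Gamma^0$ under the shear $(x,y)\mapsto(x,y+h_0(x))$, with $h_0$ smoothly cut off beyond $|x|=\frac32x_1(0)$.

### 3.3 Edges and births

We consider solutions in which the particles between the edges, called *flat* particles, form a graph $y=h(x,t)$ over $I(t)$. Let $p_j=(x_j,h(x_j))$. The edges move by
$$\frac{dx_j}{dt}=u^x(p_j)-\varsigma_j\kappa\,s(x_j)\,x_j.\tag{9}$$
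So each edge advances slowly through the flat particles. A particle that it passes is *released*.

Set $t_n=0$ for $n\le n_0$. Suppose tooth $n\ge n_0$ is the youngest, so that $J=2n+1$. Let $\beta=x_J(t)/x_J(t_n)$, and define *virtual* edges $x_{J+1}=x_J/N$ and $x_{J+2}=x_J/N^2$.

Tooth $n+1$ is *born* at the time $t_{n+1}$ when $\beta=N^{-2k}$. The virtual edges then become edges, and all particles between them are released. Let $\lambda_{n+1}(t)\in[0,1]$ be a continuous function of $\beta$ that vanishes until $\beta=2N^{-2k}$ and equals $1$ from $t_{n+1}$ on. Set $\lambda_n=1$ for $n\le n_0$.

On $I$ define
$$r_*=N^{-1}\beta^{1/k}x_J,\quad\rho=|x|+r_*,\quad D=\min_{j\le J}\Big|\frac{|x|}{x_j}-1\Big|,\quad w=1+(\kappa/D)^{1/2},\quad q=h_{xx}.$$
The scale $r_*$ is continuous across births.

Call $(\tau,h_0,c)\in[0,T]\times\mathcal X$ *admissible* if the solution and this construction exist on $[0,\tau]$ and satisfy the following conditions. At a birth they are imposed both just before and just after.

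- **(A1)** $|h_0'|<1/10$, $|h_x|<1/10$, $|h(x_j)|<x_j/10$, and $\sup|c_n|<1$.
- **(A2)** $|q|<\varepsilon^{-2}w/\rho$.
- **(A3)** $5\ell<\log(x_j/x_{j+1})<\ell^2$.
- **(A4)** $\theta_j:=\varsigma_jh_x(x_j)>\varepsilon^{2/3}$. At the birth of a tooth, every chord of the graph from $p_j$ to a point over the adjacent half of the tooth rises with slope greater than $\varepsilon^{2/3}$.

The halves of tooth $n\ge1$ meet at $x_{2n}/2$, and tooth $0$ counts as one half. For teeth present at $t=0$, the graph in (A4) is that of $h_0$. The admissible set $\mathcal U$ is relatively open.

By (6), $d\log x_j/d\sigma=-1+O^*(\varepsilon)$. Births are therefore transversal, and finite in number because $u$ is Lipschitz.

For a particle with $|z|\le N^3x_j$, put $\xi=\varsigma_j(x/x_j-1)$ and $\eta=(y-h(x_j))/x_j$. From (6) and (9),
$$(\dot\xi,\dot\eta)=(\kappa,\ 2\eta+\kappa\theta_j)+O^*\big(\varepsilon(|\xi|+|\eta|+\varepsilon^3)\big).\tag{10}$$
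In particular, a flat particle with $D\le\ell^3\kappa$ has $\dot D=-(1+o(1))\kappa$.

### 3.4 The target curvature

Choose a smooth convex function $m$ such that:

- $m=0$ for $\xi\le-5\kappa$;
- $m''\le\varepsilon^{-3/2}$ for $\xi\le0$, with equality on $[-4\kappa,0]$;
- $m''\lesssim\varepsilon^{-5/3}$ everywhere, and $m'=\varepsilon^{1/3}$ for $\xi\ge\kappa$.

Define $\Theta_0=x_1m(|x|/x_1-1)$ and
$$\Theta_n=\varepsilon^{-1/3}x_{2n+1}\,m\Big(\frac{|x|}{x_{2n+1}}-1\Big)\,m\Big(1-\frac{|x|}{x_{2n}}\Big).$$
Let $\tilde F$ be smooth and even, equal to $\operatorname{Im}F$ where $||x|-1|\ge\kappa$, with $|\tilde F''|\lesssim1/\kappa$. Choose a smooth even $b:\mathbb R\to\mathbb R^2$, supported in $1/4<|\xi|<3/4$, with $\int_0^2(2-\xi)b=(1,0)$ and $\int_0^2b=(0,1)$. Including the virtual edges in the sums, set
$$H=\delta\sum_j\lambda_{\lfloor j/2\rfloor}\varsigma_jx_j\tilde F(x/x_j)+\sum_n\lambda_nΘ_n,\qquad q^*=H_{xx}+\sum_{n\ge1}\frac{\lambda_n}{x_{2n}}\,c_n\cdot b(x/x_{2n}).$$
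These functions are continuous in time, including at births. The first sum in $H$ vanishes at $0$ and has slope $O^*(\varepsilon)$. Directly from the definitions,
$$|q^*|\lesssim\varepsilon^{-5/3}/\rho,\qquad|\partial_x^iq^*|\le C(\varepsilon,i)\rho^{-i-1},\tag{11}$$
$$x_jq^*=(1+o(1))\,m''(\xi)+O(\varepsilon^{-1})\quad\text{for }|\xi|\le\ell^2\kappa.\tag{12}$$

### 3.5 The fixed-point map

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\vartheta(\alpha,t)=\chi(D/\kappa)$ while particle $\alpha$ is flat, and $\vartheta=0$ otherwise. By (10), $\vartheta$ is nonincreasing in time. With the convention $\vartheta(\alpha,0^-)=1$,
$$\nu_\alpha=-d_t\vartheta+\vartheta(\alpha,\tau)\operatorname{Dirac}_\tau$$
is a probability measure on $[0,\tau]$.

We shall impose $\int x_\alpha^3(q-q^*)\,d\nu_\alpha=0$. This prescribes each particle's curvature shortly before its release, or at time $\tau$. On the graph, (3) reads
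$$\partial_t(x_\alpha^3q)=x_\alpha^3\tilde R,\qquad\tilde R=(1+h_x^2)^{3/2}R[u].$$
Accordingly, define $G(\tau,h_0,c)=(\hat h,\hat c)$ by $\hat h(0)=\hat h'(0)=0$ and
$$\hat h''(\alpha)=\int x_\alpha^3q^*\,d\nu_\alpha-\int_0^\tau\vartheta\,x_\alpha^3\tilde R\,dt,\qquad\hat c_n=\lambda_n(\tau)(c_n-e_n).\tag{13}$$
Here $e_n=((h-H)/x_{2n},\,(h-H)_x)$, evaluated at $x=2x_{2n}$ and $t=\tau$. For $\alpha\notin I(0)$, the formula means $\hat h''(\alpha)=q^*(\alpha,0)$.

By Lemma 2(b), $\hat h$ is locally bounded in $C^{k+1}$. Locally, only finitely many $\hat c_n$ are nonzero. The edges and birth times vary continuously with $(\tau,h_0,c)$, and $\nu_\alpha$ varies weakly continuously. Hence $G:\mathcal U\to\mathcal X$ is continuous and locally compact.

At a fixed point,
$$h(\cdot,\tau)=H(\cdot,\tau)\quad\text{on }I\cap\{D\ge2\kappa\}.\tag{14}$$
Indeed, $q=q^*$ there. For born teeth $e_n=0$, which gives (14) on the noncentral intervals. On the central interval, integration from $0$ gives $e_n=\lambda_nc_n$ for the virtual tooth. Then $c_n=\lambda_n(1-\lambda_n)c_n$, so $c_n=0$.

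**Proposition 4.** *If $\varepsilon$ is small, depending only on $k$, every admissible fixed point satisfies the following.*

*(i) The admissibility bounds improve to*
$$|h_0'|,|h_x|\lesssim\varepsilon^{1/3},\quad h(x_j)=O^*(\varepsilon x_j),\quad c_n=O^*(\varepsilon^{1/2}),\quad|q|\lesssim\varepsilon^{-5/3}w/\rho,$$
*and $9\ell\le\log(x_j/x_{j+1})\lesssim\ell$. The slopes in (A4) are $\gtrsim\varepsilon^{1/2}$.*

*(ii) $\|h_0\|_{C^{k+1}}\le C(\varepsilon,n_0)$.*

*(iii) $\tau\le C(\varepsilon)(1+\varepsilon^2/10)^{-2n_0}$.*

**Proof of Theorem 1, given Proposition 4.** Suppose every arc-chord $C^{k,1}$ datum has lifespan greater than $T$.

We first show that the set of fixed points in $\mathcal U$ is compact. By (ii), any sequence of them has a subsequence along which $\tau$ converges and $h_0$ converges in $C^{k,1/2}$ to a $C^{k,1}$ function. The limiting solution exists on $[0,T]$ by assumption. Continuous dependence bounds the number of births, so we may assume that $c$ converges too.

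The bounds (i) pass to the limit. A new condition appears only if the limiting $\tau$ is a birth time approached from below. In that case $h=H$ on the new tooth by (14), and $H$ satisfies (A4). So the limit is an admissible fixed point.

We now use homotopy invariance of the fixed-point index [17]. For a continuous, locally compact map on an open subset of $[0,T]\times\mathcal X$ with compact fixed-point set, the index on the slice $\tau$ is independent of $\tau$.

At $\tau=0$, the map is affine of finite rank. Solving $e_n=0$ from $n=n_0$ down to $n=1$ shows that its only fixed point is $(H(\cdot,0),0)$, which is admissible. The index is therefore $\pm1$, and there is a fixed point with $\tau=T$. For large $n_0$ this contradicts (iii). ∎

The rest of the paper proves Proposition 4.

## 4. Released particles

Particles that start outside $B_{\varepsilon^5}$ never enter $B_{\varepsilon^6}$, and we ignore them. The others stay in $B_{\varepsilon^4}$. The initial walls count as released at $t=0$. A particle released at a birth is assigned to the edge adjacent to its half of the tooth. Put
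$$\mathcal C=\{|x|\le\varepsilon^2y\},\qquad\Sigma=\{\xi\ge-\varepsilon^{9/10}\eta,\ \ \eta\ge\varepsilon^{3/4}\xi\}.$$

**Lemma 5.** *A released particle stays in the sector $\Sigma$ of its edge until it enters $\mathcal C$. This takes at most $25\ell$ clock units, during which $x/x_j$ changes by a factor $1+O^*(\varepsilon)$. The particle then stays in $\mathcal C\cap\{y\ge x_J\}$. For a small constant $c$, the ball of radius $cD\rho$ about a flat particle meets $\Gamma$ only in the graph.*

*Proof.* By (A4), a particle is in $\Sigma$ or $\mathcal C$ at its release. For initial wall points with $\xi<0$, use instead (A1) and the bound $|\xi|\lesssim\varepsilon\ell y/x_j$ on $\Gamma^0$.

By (10), on the side $\eta=\varepsilon^{3/4}\xi$ of $\Sigma$,
$$\dot\eta-\varepsilon^{3/4}\dot\xi=2\eta+\kappa(\theta_j-\varepsilon^{3/4})+O^*(\varepsilon^{1/4}\eta+\varepsilon^4)>0.$$
On the other side,
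$$\dot\xi+\varepsilon^{9/10}\dot\eta\ge\kappa+2\varepsilon^{9/10}\eta-O^*(\varepsilon\eta+\varepsilon^4)>0.$$
So $\Sigma$ is invariant, and inside it $\dot\eta\ge\eta+\varepsilon^3$.

Apply (6) to a point and its mirror image. This gives
$$u^x=s(|z|)\big[-x+O^*(\varepsilon|x|+\varepsilon^4|z|)\big].$$
Hence $d\log(x/x_j)/d\sigma=O^*(\varepsilon)$ until the particle enters $\mathcal C$. Initially $x/x_j\le N$, so it enters before $\eta$ reaches $N^2$, which takes at most $25\ell$ units.

The same estimate and (6) show that $\mathcal C$ is invariant and that $y$ increases there. We have $y\ge x_J$ on entry, and $x_J$ decreases.

For the last claim, a flat point is at distance $\gtrsim D\rho$ from the sectors of its own edges, from the other flat intervals, and from $\mathcal C\cap\{y\ge x_J\}$. Outside $\mathcal C$, particles assigned to $x_{2n+1}$ have $0.9x_{2n+1}\le|x|\le0.6x_{2n}$, with $|x|\le2x_1$ if $n=0$. Those assigned to $x_{2n}$ have $0.4x_{2n}\le|x|\le1.1x_{2n}$. So they are also far from the nonadjacent flat intervals. ∎

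## 5. Flat particles

### 5.1 Curvature

By Lemma 5 and (A2), Lemma 2(a) applies on the ball of radius $c\kappa\rho w^{-2}$ about a flat particle. Take $A_0=sA$ with $s=s(\rho)$. Using (5), on half of that ball,
$$\nabla u=s\big(A+O^*(\varepsilon w^{1/2})\big),\qquad\tilde R=O^*(\varepsilon^{-1}sw^{5/2}/\rho).\tag{15}$$
Along a flat particle we use the clock at scale $\rho$. Near an edge $\dot D\sim-\kappa$. Hence, over the three clock units preceding any time $t$,
$$\int w^{1/2}\,d\sigma\lesssim1,\qquad\int w^{5/2}\,d\sigma\lesssim w(t)^{1/2}.$$

Put $\mathcal J=x_\alpha(t')/x_\alpha(t)$. At a fixed point, (13) gives
$$q(t)=\int\mathcal J^3q^*(t')\,d\nu_\alpha(t')+\int_0^\tau\big(1_{t'<t}-\vartheta(t')\big)\,\mathcal J^3\tilde R(t')\,dt'.\tag{16}$$
Times $t'<t$ contribute only if $D(t')\le2\kappa$. They lie within three clock units of $t$, and there $\mathcal J\asymp1$.

For contributing times $t'>t$, we have $w\lesssim1$ on $[t,t')$. The logarithmic decay rate of $\rho$ is at most $1+1/k+o(1)$. To see this, note that $r_*$ decays at that rate in its own clock. The ratio of the clocks is at most $(\rho/r_*)^{C\varepsilon}$, and it is absorbed by the factor $r_*/\rho$. So, if $\Delta$ is the clock time from $t$ to $t'$,
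$$\mathcal J\lesssim e^{-(1-o(1))\Delta},\qquad\mathcal J\rho(t)/\rho(t')\lesssim e^{(1/k+o(1))\Delta}.\tag{17}$$

The second term of (16) is therefore $O^*(\varepsilon^{-1}w^{1/2}/\rho)$. By (11), the first is $O(\varepsilon^{-5/3}/\rho)$. This improves (A2).

If $D\le\ell^2\kappa$, then (12) gives more:
$$x_jq=q_++O^*(\varepsilon^{-1}w^{1/2}),\qquad0\le q_+\lesssim\varepsilon^{-3/2},\qquad q_+\gtrsim\varepsilon^{-3/2}\ \text{ if }D\le3\kappa.\tag{18}$$

### 5.2 Slopes and heights

Call a flat particle *quiet* if $D\ge\ell^2\kappa$ and $|x|\ge N^{-1/2}x_J$. For the next $2\ell$ clock units, or until $\tau$, it remains flat, with $D>5\kappa$, and outside the supports of all $\lambda_n\Theta_n$.

By (15) and (6), both $h_x$ and $h/x$ satisfy
$$\dot Y=2Y+O^*(\varepsilon)\tag{19}$$
along it. Integrate backward, using (A1) after $2\ell$ units or (14) at time $\tau$. For quiet particles this gives $h_x,\,h/x=O^*(\varepsilon)$.

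Now integrate (18) from $D=\ell^2\kappa$ to the edge. We obtain
$$\theta_j\gtrsim\varepsilon^{1/2},\qquad\text{and}\qquad h_x=O^*(\varepsilon^{1/2}),\ \ h=O^*(\varepsilon|x|)\ \text{ on }I\cap\{|x|\ge N^{-1/2}x_J\}.\tag{20}$$

Next consider tooth $n$ at time $t_n$, using the graph of $h_0$ if $n\le n_0$. On this tooth $\nu_\alpha$ is concentrated at $t_n$, so $q=q^*$. By (20), both $(h-H)/x$ and $(h-H)_x$ are $O^*(\varepsilon^{1/2})$ at its two edges. The moment conditions on $b$ then give $c_n=O^*(\varepsilon^{1/2})$, and $(h-H)_x=O^*(\varepsilon^{1/2})$ on the whole tooth.

For $0\le\xi\le\kappa$, the slope into the tooth is at least $\theta_j-C\varepsilon$, by (12). On the rest of the tooth,
$$h_x=\varepsilon^{1/3}\big(1-2x/x_{2n}+o(1)\big).$$
So the chord slopes in (A4) are $\gtrsim\varepsilon^{1/2}$, and $|h_x|\lesssim\varepsilon^{1/3}$. Tooth $0$ is treated in the same way, with $h_0-H$ affine.

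Finally, take a particle with $|x|<N^{-1/2}x_J$. Follow it until it enters the range of (20), is released at a birth, or reaches time $\tau$. At that moment $|h_x|\lesssim\varepsilon^{1/3}$. Integrating (19) backward for $h_x$ gives the same bound earlier. This improves (A1) and (A4).

### 5.3 Higher derivatives

In this subsection constants may depend on $\varepsilon$. Put $d=D\rho$, $\Lambda=\partial_x[u^x(x,h(x))]$, and
$$B_i=\sup_{t,\ x\in I(t)}d^{\,i+1}|\partial_x^iq|,\qquad0\le i<k.$$
These numbers are finite, because $h_0\in C^{k+1}$ and the source in (3) is $C^{k-1}$. We know that $B_0\le C$. Suppose $B_0,\dots,B_{i-1}\le C$.

Rescale to unit size the ball of radius $c(1+B_i)^{-1/(2i+1)}d$ about a flat point. Interpolation between $B_{i-1}$ and $B_i$ shows that the hypothesis of Lemma 2(b) holds if $c$ is small. Since $(i+1)/(2i+1)\le2/3$, that lemma and (15) give
$$d^{\,i}|\partial_x^i\Lambda|+d^{\,i+1}|\partial_x^i\tilde R|\le Csw^{1/2}(1+B_i)^{2/3}.\tag{21}$$
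At lower orders the same bound holds without the last factor.

Differentiate (16) $i$ times with respect to the position $x$ at time $t$. We use $\partial_xx(t')=\mathcal J$ and $\log\mathcal J=\int_t^{t'}\Lambda$. On the relevant time range,
$$\mathcal Jd(t)/d(t')\le Ce^{(1/k+o(1))|\Delta|},$$
where the value just before a birth is used for its atom. For $t'>t$ this follows from (17) and $D\ge\kappa$. For $t'<t$ it follows because $D$ decreases.

By the chain rule, (11) and (21), each derivative therefore costs at most $Cd(t)^{-1}e^{(1/k+o(1))|\Delta|}$. The same holds for derivatives of $\vartheta$ and $\nu_\alpha$. Indeed, the atoms of $\nu_\alpha$ are smooth cutoffs. Its density $-\partial_t\vartheta$ is supported in three clock units, and its derivatives involve $\Lambda$ only up to order $i-1$.

The top-order factor $(1+B_i)^{2/3}$ occurs at most once in each term. Since $i+1\le k$, the total exponential weight for $t'>t$ is
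$$\mathcal J^2e^{(i+1)(1/k+o(1))\Delta}\lesssim e^{-\Delta/2}.$$
Thus $B_i\le C(1+B_i)^{2/3}$, and so $B_i\le C$.

At $t=0$ this bounds $h_0$ in $C^{k+1}$ on $I\cap\{D\ge\kappa/2\}$. Elsewhere $h_0''=q^*(\cdot,0)$. This proves Proposition 4(ii).

## 6. The shape to first order

Call edge $j$ *settled* if $j\le J(t)-2$, and *ripe* if $j\le J(t)-4$. A generation $[t_n,t_{n+1}]$ with $n\ge n_0$ lasts $(20+o(1))k\ell$ clock units. Hence all particles released at the birth of a settled edge are already in $\mathcal C$. A ripe edge has been settled for the last $25\ell$ units, or since $t=0$.

Set $x_0=Nx_1$. Let $\Omega_j=x_jS$ for odd $j$, and $\Omega_j=\Pi\setminus x_jS$ for even $j$.

**Velocity.** Let $j$ be settled and $\varepsilon^{-2}x_{j+1}\le r\le\varepsilon x_{j-1}$. By Lemma 5 and (20), every point of $\Gamma\cap B_r$ lies either in the thin set
$$\mathcal C\cup\{|x|\le2x_{j+1}\},\tag{22}$$
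or within $O^*(\varepsilon r)$ of $\partial\Omega_j$. Each remaining region is connected, off $\Gamma$, to one side of a flat piece, and this identifies its fluid. Therefore
$$|(\Omega^+\triangle\Omega_j)\cap B_r|=O^*(\varepsilon r^2).$$

With $s=s(x_j)$, write
$$u=s\,[Az+\varsigma_j\delta x_jv(z/x_j)]+U.$$
The field $\operatorname{div}(1_\Pi A)$ is a gradient. So $U$ solves the Stokes system with gravity and the source tensor $4\delta(1_{\Omega^+}Du-s1_{\Omega_j}A)$. On the balls above, this tensor has $L^3$ mean $O^*(\varepsilon^{4/3}s)$.

Apply (7) starting from the radius $\varepsilon x_{j-1}$, where the oscillation of $\nabla U$ is $O^*(\varepsilon s)$. By parity, $\int\varphi_{x_j}\nabla U=0$. Summing over $O(\ell^2)$ dyadic scales gives
$$\langle\nabla U\rangle_{B_r}+r^{-1}\sup_{B_r}|U|=O^*(\varepsilon^{4/3}s),\qquad\varepsilon^{-2}x_{j+1}\le r\le\varepsilon^2x_{j-1}.\tag{23}$$

**Position.** Now let $j$ be ripe, and measure lengths in units of $x_j(t)$. Put
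$$r^-=(x_{j+1}/x_j)^{1/2}\le\varepsilon^{5/2},\qquad r^+=(x_{j-1}/x_j)^{1/2}\ge\varepsilon^{-5/2}.$$
Write $\mathcal E$ for any error $O^*(\varepsilon^{4/3}(|z|+r^-))$.

**Lemma 6.** *In $B_{4r^+}$, outside the thin set (22), flat particles satisfy*
$$y=\varsigma_j\delta\operatorname{Im}F(x)+\mathcal E,$$
*and released particles satisfy*
$$|x|=1+\varsigma_j\delta W(y)+\mathcal E,\qquad y\ge h(1).$$

*Proof.* Since $v^x(p_j)=O^*(\varepsilon)$, (23) gives $d\log x_j/d\sigma=-1+O^*(\varepsilon^{4/3})$. In the rescaled variables, particles therefore move by
$$(\dot x,\dot y)=(0,2y)+\varsigma_j\delta v+\mathcal E.$$

The claim for flat particles with $|x|\le\varepsilon r^-$ follows from (20). For the other quiet particles, $y=O^*(\varepsilon|x|)$, and $x$ changes by a factor $1+O^*(\varepsilon)$ in $2\ell$ units. With $x$ frozen at its starting value, (8) gives
$$\dot y=2\big(y-\varsigma_j\delta\operatorname{Im}F(x)\big)+\mathcal E.$$
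Integrate backward over $2\ell$ units, or from $\tau$. In the latter case use (14), in which the other edges contribute only $\mathcal E$ to $H$. The slope bound (20) extends the result up to the edge.

A released particle outside $\mathcal C$ left the edge, or an initial wall, at most $25\ell$ units ago. It has $x=1+O^*(\varepsilon)$, and $\eta\ge0$ is increasing. While $y\le\varepsilon$, both $v^x$ and $W(y)$ are $O^*(\varepsilon)$. For $y\ge\varepsilon$, the identity $v^x(1,y)=2yW'(y)$ gives
$$\frac d{d\sigma}\big(x-\varsigma_j\delta W(y)\big)=\mathcal E.$$
At release, and on the initial walls, $x-1-\varsigma_j\delta W(y)=O^*(\varepsilon^2)$. Integration proves the claim. ∎

## 7. The second-order gain

**Lemma 7.** *There are absolute constants $Q<4/5$ and $V$ such that every ripe edge satisfies, with errors $o(\varepsilon^2)$,*

| | $s(r^-)/s(r^+)$ | $-u^x(p_j)/(x_js(r^+))$ |
|---|---|---|
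| $j$ odd | $1-Q\delta^2$ | $1-V\delta^2$ |
| $j$ even | $1+(2-Q)\delta^2$ | $1+(2-V)\delta^2$ |

*Proof.* **Step 1: test functions.** Keep the units $x_j=1$, and put
$$[\psi,\Phi]=(\psi_{xx}-\psi_{yy})(\Phi_{xx}-\Phi_{yy})+4\psi_{xy}\Phi_{xy}.$$
For compactly supported $\Phi$, the weak form of (2) is
$$\int\psi\,\Delta^2\Phi=-2\delta\int_{\Omega^+}[\psi,\Phi]+\text{gravity term}.\tag{24}$$

Let $E=|z|^2\log|z|/(8\pi)$ be the fundamental solution of $\Delta^2$, and let $E_r=E*\varphi_r$. The moment conditions on $\varphi$ give $E_r=E$ outside $B_r$. Let $p=p_j$ and let $\tilde p$ be its mirror image. We use
$$\Phi^1=\partial_x\partial_y(E_{r^-}-E_{r^+}),$$
$$\Phi^2=\tfrac12\partial_y(E-E_{r^+})(z-p)-\tfrac12\partial_y(E-E_{r^+})(z-\tilde p).$$
For $\Phi^1$, the left side of (24) is $s(r^-)-s(r^+)$. For $\Phi^2$, by (5) and symmetry, it is
$$u^x(p)-(u^x*\varphi_{r^+})(p)=u^x(p)+s(r^+)+O(\varepsilon s/r^+).$$
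Both functions are supported in $B_{2r^+}$, and
$$|\nabla^2\Phi^1|\lesssim(|z|+r^-)^{-2},\qquad|\nabla^2\Phi^2|\lesssim|z-p|^{-1}|z-\tilde p|^{-1}.$$
The gravity term is bounded by a constant times the unscaled radius of the support. By (4), it is $O(\varepsilon^3s)$.

**Step 2: expansion.** By (23) and Hölder's inequality on dyadic annuli, the right side of (24) is
$$-2\delta s\Big(\int_{\Omega^+}4\Phi_{xy}+\varsigma_j\delta\int_{\Omega^+}[\psi_1,\Phi]\Big)+O^*(\varepsilon^{7/3}s).\tag{25}$$
For $\Phi^2$, move the origin vertically to the height of $p$. This changes the second integral by $o(1)$. Put $Y=\operatorname{Im}F$ for $\Phi^1$, and $Y=\operatorname{Im}F-\operatorname{Im}F(1)$ for $\Phi^2$.

In both cases $\Phi$ is now odd in $x$ and in $y$. Integration in $y$ gives $\int_{\Omega_j}\Phi_{xy}=0$. Thus there is no first-order term.

By Lemma 6, the first integral in (25) is an integral over thin strips along $\partial\Omega_j$. Their signed widths are $\varsigma_j\delta Y$ along the bottom and $\varsigma_j\delta W$ along the walls. The errors $\mathcal E$ and the set (22) contribute $O^*(\varepsilon^{4/3})$. Freezing $\Phi_{xy}$ across the strips costs $O^*(\varepsilon^2)$. Near the singular point $p$ of $\Phi^2$, this uses that the widths are $O(\varepsilon r\log(2/r))$ at distance $r$ from $p$.

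In the second integral we may replace $\Omega^+$ by $\Omega_j$, because $|yf'|\lesssim\min(|z|,|z|^{-1})$. Define
$$B_S=-2\int_S[\psi_1,\Phi]+8\int_{-1}^1\Phi_{xy}(x,0)Y\,dx-16\int_0^\infty\Phi_{xy}(1,y)W\,dy,$$
$$B_\Pi=-2\int_\Pi[\psi_1,\Phi]+8\int_{\mathbb R}\Phi_{xy}(x,0)Y\,dx.$$
Then (25) equals $\delta^2s(B_S+o(1))$ for odd $j$, and $\delta^2s(B_S-B_\Pi+o(1))$ for even $j$.

The volume term in $B_\Pi$ vanishes. Indeed, $v$ is a Stokes flow in $\Pi$ with zero shear stress on $y=0$, by (8), and the test velocity is tangent to that line.

By dominated convergence we may now let $r^-\to0$ and $r^+\to\infty$. Define $-Q$ and $V$ to be the limits of $B_S$ for $\Phi^1$ and $\Phi^2$, respectively.

**Step 3: the values of $B_\Pi$.** In the limit, $\Phi^1=xy/(4\pi|z|^2)$ and $\Phi^2_y(x,0)=-\frac18\operatorname{Im}f$. Integration by parts gives $B_\Pi=-8\int\Phi_y(x,0)\operatorname{Im}f\,dx$. Hence
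$$B_\Pi(\Phi^1)=-\frac2\pi\int_{\mathbb R}\frac{\operatorname{Im}f}x\,dx=-2,\qquad B_\Pi(\Phi^2)=\int_{\mathbb R}(\operatorname{Im}f)^2=\int_{\mathbb R}(\operatorname{Re}f)^2=2.$$
This proves the table.

**Step 4: the bound on $Q$.** Let $\phi$ be the polar angle. Then
$$\Phi^1_{xx}-\Phi^1_{yy}=\frac{\sin4\phi}{2\pi|z|^2},\qquad\Phi^1_{xy}=-\frac{\cos4\phi}{4\pi|z|^2},\qquad[\psi_1,\Phi^1]=\frac{2y\operatorname{Im}(e^{4i\phi}f')}{\pi|z|^2}.$$

For the volume term of $B_S$, integrate along rays. Then substitute $\zeta=e^{2i\phi}$ and deform the contour to the real axis:
$$-\frac8\pi\int_0^{\pi/2}\sin\phi\,\operatorname{Im}\big(e^{3i\phi}(f(1+i\tan\phi)-1)\big)\,d\phi=-\frac2{\pi^2}\int_{-1}^1(\zeta-1)\log\Big|\frac{1+3\zeta}{1-\zeta}\Big|\,d\zeta .$$
This equals $-8(3-2\log2)/(9\pi^2)>-0.15$.

On $[-1,1]$ we have $\operatorname{Im}F=\frac1\pi\sum_{n\ge1}\frac{x^{2n}}{n(2n-1)}$. So the bottom term is
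$$-\frac4{\pi^2}\sum_{n\ge1}\frac1{n(2n-1)^2}=-1+\frac{8\log2}{\pi^2}>-0.44.$$

For the wall term, integrate by parts and put $t=y^2$:
$$-\frac1\pi\int_0^\infty W'\sin4\phi\,dy=-\frac1{\pi^2}\int_0^\infty\frac{(1-t)\log(1+4/t)}{(1+t)^2}\,dt.$$
Replacing $1-t$ by $1$ bounds this below by $-4\log4/(3\pi^2)>-0.19$.

Adding the three terms gives $Q<0.78$. ∎

## 8. End of the proof of Proposition 4

Let $\omega_j=-\frac d{dt}\log x_j>0$. By (4), (6) and (A3), we always have $\omega_{j+1}/\omega_j=1+O^*(\varepsilon)$.

For a ripe edge, (9), Lemma 7 and $\kappa=\delta^2/2$ give
$$\frac{\omega_j}{s(r^+)}=\begin{cases}1+(\frac12-V+o(1))\delta^2,&j\text{ odd},\\[2pt]1+(\frac32-V+o(1))\delta^2,&j\text{ even}.\end{cases}$$
In unscaled variables, the radius $r^-$ of edge $j$ is the radius $r^+$ of edge $j+1$. So, for both parities,
$$\frac{\omega_{j+1}}{\omega_j}=1+(1-Q+o(1))\delta^2\ \ge\ 1+\frac{\varepsilon^2}{10}\qquad\text{whenever }J(t)\ge j+5.\tag{26}$$

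Let $L_j=\int\omega_j\,dt$, taken from the birth of edge $j$ to $\tau$. The times with $J(t)\le j+4$ cover at most three generations, so they contribute at most $L=100k\ell$ to $L_j$. Hence
$$L_{j+1}\ge(1+\varepsilon^2/10)(L_j-L),\qquad L_{J(\tau)}\le L.$$
Downward induction gives $L_j\le11L\varepsilon^{-2}$ for all $j$.

The gap $\log(x_j/x_{j+1})$ starts at $10\ell$. It changes by $O^*(\varepsilon)$ while $J(t)\le j+4$. Afterwards it increases, by (26), and its total increase is $O(\varepsilon^2L_j)=O(\ell)$. This improves (A3) and completes the proof of (i).

For $j\le2n_0-4$, inequality (26) holds from $t=0$ on. Therefore
$$L_1\le11L\varepsilon^{-2}(1+\varepsilon^2/10)^{-(2n_0-4)}.$$
On the other hand, $x_1(0)=\varepsilon^{20}$ and $\tau\le\varepsilon^{10}$. So Lemma 3 gives $\omega_1\asymp1$ on $[0,\tau]$, and $L_1\gtrsim\tau$. This proves (iii), and with it Proposition 4 and Theorem 1. ∎
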